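\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.15in]{geometry}

\title[Bertini theorems without resolution]{Bertini theorems for log canonical pairs\\ without resolution of singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Frac}{Frac}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
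\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\Step}[2]{\medskip\noindent{\bf Step #1.} {\em #2}\par\nopagebreak}

\begin{document}

\begin{abstract}
On a log canonical pair in positive characteristic, the general members of a base point free linear system have log canonical thresholds bounded away from zero. Hence semi-ample perturbations preserve log canonical and klt singularities over any perfect field. We also prove that log canonical thresholds are constructible in projective families. The results hold in every dimension and do not assume resolution of singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,\Delta)$ be a log canonical pair and let $\varphi:X\to\P^N$ be a morphism. In characteristic zero, $(X,\Delta+\varphi^*H)$ is log canonical for a general hyperplane $H$: one passes to a log resolution and applies Bertini's theorem there \cite[Lemma 5.17]{KM98}. In positive characteristic, log resolutions have been established only up to dimension three \cite{CP19}, and the conclusion is false even for closed immersions (Example \ref{e-sharp}). Tanaka \cite{Tan22} showed that it becomes true after a purely transcendental extension of the base field, with $H$ the generic hyperplane.

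In this paper we keep the base field. We prove that it is enough to put a fixed positive coefficient in front of $H$.

\begin{thm}[Theorem \ref{t-Bertini}]\label{intro-1}
Let $(X,\Delta)$ be a log canonical pair over an algebraically closed field of characteristic $p>0$, and let $\varphi:X\to\P^N$ be a morphism. Then there exists $c\in\Q_{>0}$ such that $(X,\Delta+c\,\varphi^*H)$ is log canonical for a general hyperplane $H$.
\end{thm}

This gives the form in which Bertini's theorem is used in the minimal model program.

\begin{thm}[Theorem \ref{t-perturb}]\label{intro-2}
Fix $\mathbb K\in\{\Q,\R\}$. Let $(X,\Delta)$ be a log canonical (resp.\ klt) pair over a perfect field of characteristic $p>0$, and let $B$ be a semi-ample $\mathbb K$-Cartier $\mathbb K$-divisor. Then there exists an effective $B'\sim_{\mathbb K}B$ such that $(X,\Delta+B')$ is log canonical (resp.\ klt).
\end{thm}

\begin{rem}
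For projective pairs admitting a log resolution, Theorem \ref{intro-2} is due to Tanaka \cite{Tan17} over $F$-finite fields containing an infinite perfect field. Das \cite{Das17} weakened the assumption on the field and Lee \cite{Lee26} removed it, both assuming log resolutions. The version in \cite{Tan22} needs no resolution, but it enlarges the base field. For very ample systems, Bertini theorems hold for $F$-pure and strongly $F$-regular singularities \cite{SZ13} and for many klt threefolds \cite{ST20}, whereas they fail for $F$-rational singularities \cite{PS26}.

Here $X$ need not be proper. On the other hand, $\Delta$ is a $\Q$-divisor, and we treat neither imperfect fields nor mixed characteristic.
\end{rem}

To pass from the generic hyperplane to general ones, we establish another statement which is usually deduced from a resolution.

\begin{thm}[Theorem \ref{t-family}]\label{intro-3}
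In a projective family of pairs in positive characteristic, a general fibre is log canonical (resp.\ klt) if and only if the geometric generic fibre is. In that case they have the same log canonical threshold with respect to a given effective Cartier divisor on the total space.
\end{thm}

All three theorems rest on Theorem \ref{t-main}. It states that the sum of the log discrepancy and a piecewise linear function attains its infimum at a divisorial valuation of bounded ramification. The bound depends only on the dimension and the degrees of the equations, and not on $p$.

\medskip

\textbf{Overview of contents and ideas of proofs:}
In Section \ref{s-prelim}, we express log discrepancies of arbitrary valuations by Jacobians and introduce the Wronskians attached to Frobenius. Section \ref{s-approx} shows that every valuation can be approximated by divisorial ones with almost no increase of the log discrepancy. Section \ref{s-filt} produces valuations of small log discrepancy from a filtration on which the Wronskians are bounded. These two tools replace log resolutions.

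Theorem \ref{t-main} is proved in Section \ref{s-min} by minimising over one coordinate at a time. Each step is a problem on a Berkovich line, and by induction the function to be minimised has slopes in $\frac1N\Z$. The main estimate (Proposition \ref{p-move}) says that, at a point whose key polynomial has degree $m$, the outward slope is at most $O(m^{-1/(n+1)})$. For large $m$ this slope is therefore non-positive, and we may move to a simpler point. Section \ref{s-Bertini} contains the applications.

Several ingredients go back to earlier work. The Jacobian formula for log discrepancies is Temkin's K\"ahler seminorm \cite{Tem16}; see \cite{Can17} for another approach in characteristic $p$. Descent along a tree is modelled on the two-dimensional argument of Favre--Jonsson \cite{FJ05}. Interpolating two filtrations to control log discrepancies is an idea from K-stability \cite{XZ21}, and deriving piecewise linearity from integrality is familiar from finite generation \cite{CL12}. Section \ref{s-approx} borrows an averaging argument from Ax \cite{Ax70} and a finiteness argument from Christol \cite{Chr79}.

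\section{Preliminaries}\label{s-prelim}

\subsection{Notation}\label{ss-notation}

\begin{enumerate}
\item Unless otherwise stated, $k$ is an algebraically closed field of characteristic $p>0$, and $q$ is a power of $p$. A {\em function field} is a finitely generated extension of $k$.
\item A {\em pair} $(X,\Delta)$ consists of a normal variety and a $\Q$-divisor, not necessarily effective, such that $K_X+\Delta$ is $\Q$-Cartier. It is {\em lc} (resp.\ {\em klt}) if the log discrepancy $A_{X,\Delta}(w)$ is non-negative (resp.\ positive) for all divisorial valuations $w$ centred on $X$.
\item Valuations are real-valued and trivial on $k$, unless otherwise stated. A {\em divisorial} valuation is a positive rational multiple of some $\ord_E$. Its restriction to a subfield is divisorial or trivial. Its extensions to a finite extension are divisorial and finite in number.
\item We write $\gr_vF$ for the graded ring of a valuation $v$, and $\ini(f)$ for the initial form of $f$. The {\em Gauss extension} of a valuation $u$ from $L$ to $L(z)$ with value $\mu$ is $\sum a_iz^i\mapsto\min(u(a_i)+i\mu)$. An extension is of this form if and only if $\ini(z)$ is transcendental over $\gr_uL$.
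\item\label{n-rigid} A valuation is {\em monomial in} a tuple $b$ if the initial forms of its entries are algebraically independent over $k$. Let $u$ be a divisorial valuation on $L$. It is monomial in some transcendence basis $b$, and $u|_{k(b)}$ has finitely many extensions to $L$. Hence there is a finite set $\Sigma\supset b$ such that $u$ is the only valuation that is monomial in $b$ and agrees with $u$ on $\Sigma$.
\end{enumerate}

\subsection{Log discrepancies and Wronskians}

Let $F$ be a function field of transcendence degree $n$, and let $0\ne\sigma\in\Omega^n_{F/k}$. For $f=(f_1,\dots,f_n)$, set $df:=df_1\wedge\dots\wedge df_n$ and $J(f):=df/\sigma$. Thus $f$ is a $p$-basis if and only if $J(f)\neq0$.

\begin{dfn}
For a valuation $v$ on $F$, we set
\[
A_\sigma(v):=\sup_f\Big(\sum_i v(f_i)-v(J(f))\Big)\in\R\cup\{\infty\},
\]
where $f$ runs over all $p$-bases.
\end{dfn}

Suppose that $v$ is a monomial valuation at a smooth point of a model, with respect to a regular system of parameters. Complete the parameters by units to \'etale coordinates $z$. The derivations $z_i\partial/\partial z_i$ do not decrease $v$, so the supremum is attained at $f=z$. In particular, $A_\sigma(\ord_E)=1+\ord_E(\sigma)$.

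If $v$ is a valuation on $F(t)$ with restriction $w$ to $F$, then
\begin{equation}\label{e-Gauss}
A_{\sigma\wedge dt}(v)\ge A_\sigma(w)+v(t).
\end{equation}
Equality holds if $w$ is divisorial or trivial and $v$ is a Gauss extension.

Set $Q:=q^n$ and $c_q:=Q(q-1)/2$. For a $p$-basis $x$, the monomials $x^\alpha$ with $\alpha\in\{0,\dots,q-1\}^n$ form a basis of $F$ over $F^q$. Given $f_1,\dots,f_Q\in F$, write $f_j=\sum a_{j\alpha}x^\alpha$ with $a_{j\alpha}\in F^q$, and define the {\em Wronskian}
\[
W_q(f_1,\dots,f_Q):=\det(a_{j\alpha})\,J(x)^{c_q}=\det(\partial^\alpha f_j)\,J(x)^{c_q}.
\]
Here $\partial^\alpha$ is the Hasse derivative with respect to $x$. The two determinants agree because $(\partial^\alpha x^\beta)$ is unitriangular.

\begin{lem}\label{l-W}
The map $W_q$ is $F^q$-multilinear and independent of $x$. For $h\in F$ and $f\in F^n$, it holds that $W_q((hf^\alpha)_\alpha)=h^QJ(f)^{c_q}$.
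\end{lem}

\begin{proof}
Multiplication by $h$ has determinant $h^Q$ over $F^q$. So it suffices to show that the matrix of $(f^\beta)$ in the basis $(x^\alpha)$ has determinant $(df/dx)^{c_q}$. We have $F\otimes_{F^q}F=F[\xi]/(\xi_1^q,\dots,\xi_n^q)$ with $\xi_i=1\otimes x_i-x_i\otimes1$. Up to unitriangular matrices, the matrix in question is a substitution in the $\xi_i$ whose linear part is the Jacobian matrix. Its determinant can be computed on the associated graded ring, where it is a character of $\mathrm{GL}_n$. Evaluating on scalars shows that this character is $\det^{c_q}$.
\end{proof}

\subsection{Key polynomials}\label{ss-key}

Let $u$ be a divisorial valuation on $L$, and let $u'$ be a divisorial extension to $L(y)$. By MacLane \cite{Mac36}, $u'$ is an inductive valuation. Let $\phi\in L[y]$ be the last key polynomial in a minimal representation. Set $m:=\deg\phi$ and $\lambda:=u'(\phi)$, and let $\Gamma$ be the group generated by the values of the polynomials of degree $<m$. We use the following standard facts (see also \cite[Section 4]{Rut14}).
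\begin{enumerate}
\item[(K1)] The polynomial $\phi$ is irreducible over the completion of $L$. Hence, for every $\mu\in\Q$, the Gauss extension of $u$ to $L(\phi)$ with value $\mu$ has a unique extension $u'_\mu$ to $L(y)$. We have $u'_\lambda=u'$.
\item[(K2)] There is $\lambda_0\in\Gamma\cup\{-\infty\}$ with $\lambda_0<\lambda$ such that, for $\mu>\lambda_0$, the valuation $u'_\mu$ has key polynomial $\phi$, the same group $\Gamma$, and value group $\Gamma+\Z\mu$. If $m>1$, then $\lambda_0$ is finite, and $u'_{\lambda_0}$ has value group $\Gamma$ and a key polynomial of degree $<m$.
\item[(K3)] We have $[\Gamma:u(L^\times)]\le m$. The field $\Frac(\gr_{u'}L(y))$ has degree $m$ over $\Frac(\gr_uL)(\ini\phi)$, and it is spanned by initial forms of polynomials.
\end{enumerate}

\section{Approximation by divisorial valuations}\label{s-approx}

In this section, $F$ and $\sigma$ are as above and $A:=A_\sigma$.

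\subsection{Almost orthogonal $p$-bases}

\begin{lem}\label{l-orth}
Let $v$ be a valuation with $A(v)<\infty$, and let $\eta>0$. Then there is a $p$-basis $x$ with the following property. For every $q$ and every $f=\sum a_\alpha x^\alpha$ with $a_\alpha\in F^q$ and $0\le\alpha_i<q$, it holds that $v(a_\alpha x^\alpha)\ge v(f)-q\eta$ for all $\alpha$.
\end{lem}

\begin{proof}
Take a $p$-basis $y$ and set $K_i:=F^p(y_1,\dots,y_i)$. Subtracting an element of $K_{i-1}$ from $y_i$ does not change $dy$. As $A(v)<\infty$, the number $d_i:=\sup_{a\in K_{i-1}}v(y_i-a)$ is finite. Choose $x_i\in y_i+K_{i-1}$ with $v(x_i)\ge d_i-\eta/n$.

Extend $v$ to an algebraic closure. Let $b$ have degree $<p$ over $K_{i-1}$, and let $\bar b$ be the mean of its conjugates over the henselisation of $K_{i-1}$. Conjugation preserves $v$ and fixes $x_i$, so $v(x_i-b)\le v(x_i-\bar b)$. Since $K_{i-1}$ is dense in its henselisation, the latter is at most $d_i$. Therefore
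\[
v(x_i-b)\le\min(v(x_i),v(b))+\eta/n.
\]
Factorising a polynomial of degree $<p$ over $K_{i-1}$, we obtain
\[
v\Big(\sum_{l<p}c_lx_i^l\Big)\le\min_l v(c_lx_i^l)+(p-1)\eta/n\qquad(c_l\in K_{i-1}).
\]
Applying this for $i=n,\dots,1$ proves the case $q=p$ with error $(p-1)\eta$. Iterating, we get the error $(p-1)\eta(1+p+\dots+q/p)<q\eta$.
\end{proof}

\begin{cor}\label{c-W}
Every valuation $v$ satisfies $v(W_q(f_1,\dots,f_Q))\ge\sum v(f_j)-c_qA(v)$.
\end{cor}

\begin{proof}
We may assume that $A(v)<\infty$. Computing $W_q$ in the $p$-basis of Lemma \ref{l-orth} gives the inequality up to the error $Qq\eta$. Let $\eta\to0$.
\end{proof}

\subsection{Approximation over a fixed base}

\begin{prop}\label{p-approx}
Let $L\subset F$ be a function field with a divisorial valuation $u$, and let $v$ be an extension of $u$ to $F$ with $A(v)<\infty$. Let $\Sigma\subset F^\times$ be finite and let $\epsilon>0$. Then $u$ has a divisorial extension $w'$ to $F$ such that $A(w')\le A(v)+\epsilon$ and $|w'-v|\le\epsilon$ on $\Sigma$.
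\end{prop}

\begin{proof}
Fix a small $\eta>0$ and take $x$ as in Lemma \ref{l-orth}. Enlarge $\Sigma$ so that it contains the $x_i$, the element $J(x)$, generators of $F$, and the set attached to $u$ in Subsection \ref{ss-notation}(\ref{n-rigid}).

Write $f=\sum_{0\le\alpha_i<p}x^\alpha\Lambda_\alpha(f)^p$. For each prime divisor $E$ on a normal projective model of $F$, there is a constant $e_E$ with $\ord_E\Lambda_\alpha(f)\ge\lfloor\ord_E(f)/p\rfloor-e_E$ for all $f$. We may take $e_E=0$ for almost all $E$. Hence the sections of a large effective divisor form a finite-dimensional $k$-subspace $V\supset\Sigma$ which is stable under all $\Lambda_\alpha$. Fix a basis of $V$ adapted to the filtration defined by $v$.

There is a divisorial extension $w$ of $u$ with $|w-v|\le\eta$ on this basis and on $\Sigma$. Indeed, let $\pi$ be a uniformiser of $u$. The required inequalities follow once $\MO_w$ contains finitely many elements of $\MO_v$ of the form $(f^a/\pi^b)^{\pm1}$. Take a normal $\MO_u$-subalgebra of $\MO_v$ of finite type which contains them and has fraction field $F$, and localise it at a minimal prime of $\pi$.

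By the choice of the basis, $w\ge v-\eta$ on $V$. Let $f\in\Sigma$, and write $f=\sum x^\alpha f_\alpha^q$ with $0\le\alpha_i<q$. Then $f_\alpha\in V$, so
\[
w(x^\alpha f_\alpha^q)\ge v(x^\alpha f_\alpha^q)-(n+1)q\eta\ge w(f)-(n+3)q\eta.
\]
Given $\beta\neq0$, let $q$ be the least power of $p$ exceeding all $\beta_i$. The operator $x^\beta\partial^\beta$ multiplies each $x^\alpha f^q_\alpha$ by an integer, and $q\le p|\beta|$. Thus
\begin{equation}\label{e-Taylor}
w(x^\beta\partial^\beta f)\ge w(f)-(n+3)p\eta|\beta|.
\end{equation}

Choose $r\in\Q$ with $(n+3)p\eta<r<(n+4)p\eta$. Consider the series $\sum a_\beta\xi^\beta\in F[[\xi_1,\dots,\xi_n]]$ with $w(a_\beta)+r|\beta|\to\infty$. They form a ring $\mathcal T$, which carries the Gauss valuation $\min(w(a_\beta)+r|\beta|)$. By (\ref{e-Taylor}), the Taylor homomorphism $\iota(f):=\sum x^\beta\partial^\beta(f)\xi^\beta$ embeds $F$ into $\Frac\mathcal T$. Let $w'$ be the pullback of the Gauss valuation. Since $\iota(x_i)=x_i(1+\xi_i)$, the field $\iota(F)$ lies in a finite extension of $F(\xi)$. Hence $w'$ is divisorial or trivial.

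For $f\in\Sigma$, the elements $\iota(f)$ and $f$ have the same initial form by (\ref{e-Taylor}). So $w'=w$ on $\Sigma$, and $w'$ is monomial in the basis $b$ of Subsection \ref{ss-notation}(\ref{n-rigid}). This shows that $w'|_L=u$.

Finally, $\partial\iota(f)/\partial\xi_i=x_i\,\iota(\partial f/\partial x_i)$. Hence $\partial/\partial x_i$ lowers $w'$ by at most $w'(x_i)+r$, and
\[
A(w')\le\sum w'(x_i)-w'(J(x))+nr\le A(v)+(n+1)\eta+nr.\qedhere
\]
\end{proof}

\subsection{Perturbing a divisorial valuation}\label{ss-residual}

Let $v$ be divisorial and set $E:=\Frac(\gr_vF)$, a function field of transcendence degree $n$. Let $z$ consist of a uniformiser of $v$ and lifts of a $p$-basis of its residue field. Then $\ini(z)$ is a $p$-basis of $E$. We equip $E$ with the form
\[
\bar\sigma:=d(\ini z)/\ini(J(z)),
\]
and write $\bar W_q$ and $\bar A$ for its Wronskians and log discrepancy. The monomials $z^\alpha$ are $v$-orthogonal over $F^q$. Therefore:
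\begin{equation}\label{e-residual}
\begin{gathered}
\bar W_q(\ini f_1,\dots,\ini f_Q)\text{ is the class of }W_q(f_1,\dots,f_Q)\\
\text{in the part of $\gr_vF$ of weight }\textstyle\sum v(f_j)-c_qA(v).
\end{gathered}
\end{equation}

\begin{lem}\label{l-perturb}
Let $L\subset F$ be a function field on which $v$ is non-trivial, and let $\Sigma\subset F^\times$ be finite. Let $u$ be a divisorial valuation on $E$ which is trivial on $\gr_vL$, and let $\phi\in\Sigma$ satisfy $u(\ini\phi)\ne0$. Then, for every small $\eta\in\Q_{>0}$, there is a divisorial valuation $v_\eta$ on $F$ such that the following hold.
\begin{enumerate}
\item $v_\eta(f)=v(f)+\eta\,u(\ini f)$ for $f\in\Sigma$.
\item The restriction of $v_\eta$ to $L(\phi)$ is a Gauss extension of $v|_L$.
\item $A(v_\eta)\le A(v)+\eta\bar A(u)$.
\end{enumerate}
\end{lem}

\begin{proof}
The map $f\mapsto(v(f),u(\ini f))\in\Q^2$, with the lexicographic order, is an Abhyankar valuation $\tilde v$ of rational rank two. By \cite[Theorem 1.1]{KK05}, such a valuation is centred at a smooth point of codimension two on some model, at which any given finitely many elements of its valuation ring are monomials, up to units, in regular parameters $z_1,z_2$. We may thus assume that $\tilde v(z_1)$ and $\tilde v(z_2)$ are linearly independent. Then $\tilde v$ and $v$ are monomial valuations at this point.

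Let $v_\eta$ be the monomial valuation with weights $v(z_i)+\eta\,u(\ini z_i)$. A fixed $f$ has the same leading term for $v_\eta$ as for $\tilde v$ when $\eta$ is small. This proves (1), for any finite set.

Let $b$ be a transcendence basis of $L$ in which $v$ is monomial. The leading terms of $b$ for $\tilde v$ are algebraically independent, as $u$ is trivial on $\gr_vL$. Their second weights vanish and that of $\phi$ does not. Hence $v_\eta$ is monomial in $(b,\phi)$. Together with (1) and Subsection \ref{ss-notation}(\ref{n-rigid}), this proves (2).

Complete $z_1,z_2$ by units to \'etale coordinates $z$. Both $A(v)$ and $A(v_\eta)$ are attained at $z$. By (1),
\[
A(v_\eta)=A(v)+\eta\Big(\sum u(\ini z_i)-u(\ini J(z))\Big).
\]
By (\ref{e-residual}) and Lemma \ref{l-W}, $\ini J(z)$ and $d(\ini z)/\bar\sigma$ have the same $c_p$-th power. So the bracket is at most $\bar A(u)$.
\end{proof}

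\section{Filtrations with bounded Wronskians}\label{s-filt}

\subsection{Boundary valuations}

Let $R\subset F$ be a $k$-subalgebra with fraction field $F$, stable under all $W_q$. We call a prime $\p$ of $R$ {\em good} if $R_\p$ is regular and essentially of finite type over $k$, and $\sigma$ generates $\Omega^n_{R_\p/k}$.

A {\em filtration} is a map $\nu:R\to\R\cup\{\infty\}$ with $\nu(0)=\infty$, $\nu(k^\times)=0$, $\nu(fg)\ge\nu(f)+\nu(g)$ and $\nu(f+g)\ge\min(\nu(f),\nu(g))$. A multiplicative filtration is a {\em semivaluation}. Its {\em kernel} is the prime ideal on which it is infinite.

\begin{dfn}
A filtration $\nu$ is {\em $\gamma$-bounded} if there are numbers $\epsilon_q\to0$ such that, for all $q$ and all $f_j\in R$,
\[
\nu(W_q(f_1,\dots,f_Q))\ge\sum\nu(f_j)-c_q(\gamma+\epsilon_q).
\]
\end{dfn}

Set $\bar\nu(f):=\lim\nu(f^l)/l$, and let $\cM(\nu)$ be the space of semivaluations $w\ge\nu$. It is non-empty and compact, and $\bar\nu(f)=\min_{w\in\cM(\nu)}w(f)$ \cite[Theorems 1.2.1 and 1.3.1]{Ber90}. A {\em boundary} is a closed subset on which all these minima are attained. Minimal boundaries exist by Zorn's lemma.

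For $f\in R^n$ we have $J(f)^{c_p}\in R$. So $w(J(f))$ makes sense for every semivaluation $w$.

\begin{lem}\label{l-kernel}
Let $u$ be a semivaluation with good kernel $\p$. Assume that $u(J(f))\ge\sum u(f_i)-\gamma$ for all $f\in R^n$. Then $u$ is a valuation and $A_\sigma(u)\le\gamma$.
\end{lem}

\begin{proof}
Denominators in a $p$-basis can be cleared by $p$-th powers. If $\p\neq0$, then there is $f\in R^n$ such that $f_1\in\p$ and $J(f)$ is a unit of $R_\p$, a contradiction. The bound on $A_\sigma(u)$ follows from the definition.
\end{proof}

\begin{prop}\label{p-boundary}
Let $\nu$ be $\gamma$-bounded, and let $u$ be a point of a minimal boundary $\cB$. If the kernel of $u$ is good, then $u$ is a valuation and $A_\sigma(u)\le\gamma$.
\end{prop}

\begin{proof}
We check the assumption of Lemma \ref{l-kernel}. Let $f\in R^n$, and take real numbers $a_i<u(f_i)$ and $b>u(J(f))$. It suffices to show that $b\ge\sum a_i-\gamma$.

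Let $U\subset\cB$ be the neighbourhood of $u$ defined by $w(f_i)>a_i$ and $w(J(f))<b$. By minimality, there is $h\in R$ whose minimum $\beta:=\bar\nu(h)$ is finite and is attained in $\cB$ only at points of $U$. Replacing $h$ by a high power, we get $\bar\nu(hf_i)\ge\beta+a_i$ for all $i$.

Fix $\epsilon>0$. For $0\le\alpha_i<q$, write $h^{nq}f^\alpha=h^{nq-|\alpha|}\prod(hf_i)^{\alpha_i}$. This gives
\[
\nu(h^{nq}f^\alpha)\ge nq(\beta-\epsilon)+\sum\alpha_ia_i-C,
\]
where $C$ is independent of $q$ and $\alpha$. The Wronskian of these elements is $h^{nqQ}J(f)^{c_q}$. Evaluating it at a point $w\in U$ with $w(h)=\beta$, we obtain
\[
nqQ\beta+c_qb\ge nqQ(\beta-\epsilon)+c_q\sum a_i-QC-c_q(\gamma+\epsilon_q).
\]
Divide by $c_q$, let $q\to\infty$, and then let $\epsilon\to0$.
\end{proof}

\subsection{A volume estimate}

A {\em degree function} on an algebra over a field $K$ is a non-negative function $\delta$ on the non-zero elements, vanishing on $K^\times$, such that $-\delta$ is a filtration. We call $\delta$ $\gamma$-bounded if $-\delta$ is.

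\begin{prop}\label{p-volume}
Let $E_0\subset\dots\subset E_d\subset E$ be function fields with $[E:E_d]<\infty$. Fix a non-zero top form on $E$, with Wronskians $\bar W_q$ and log discrepancy $\bar A$. Let $G$ be an $E_0$-subalgebra of $E$ with fraction field $E$, which is stable under all $\bar W_q$ and contained in a finitely generated $E_0$-subalgebra of $E$. Set $G_i:=E_iG$. Let $C,D_0,S_1,\dots,S_d>0$ and set $D_i:=D_{i-1}+2S_i$. Assume the following.
\begin{enumerate}
\item For $1\le i\le d$, there is $Y_i\in G_{i-1}\cap E_i$, transcendental over $E_{i-1}$, such that $E_i$ has finite degree $m_i$ over $E_{i-1}(Y_i)$ and is spanned by elements of $G_{i-1}$.
\item $G$ has a $D_0$-bounded degree function $\deg$ with $\dim_{E_0}\{\deg\le\rho\}\le C(\rho+1)^d$.
\item If a valuation $u$ on $E$ is trivial on $E_{i-1}$, and satisfies $\bar A(u)\le D_{i-1}$ and $u\ge-\deg$ on $G$, then $u(Y_i)\ge-S_i$.
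\end{enumerate}
Then $m_1\cdots m_d\le 2^{d(d+1)/2}\,d!\,C\,S_1\cdots S_d$.
\end{prop}

\begin{proof}
Set $r:=d-i$. A non-zero finite-dimensional $E_i$-subspace $V\subset E$ generates an invertible sheaf on some normal projective model of $E$ over $E_i$. Let $(V^r)$ be its top self-intersection number over $E_i$ (cf.\ \cite{KK10}); for $r=0$ this is $[E:E_d]$. It increases with $V$. For a degree function $\delta$ on $G_i$, set
\[
\vol(\delta):=\sup\{(V^r)/\rho^r\mid V\subset G_i,\ \delta<\rho\text{ on }V\}.
\]

Let $\mathcal U_i$ be the set of valuations $u$ which are trivial on $E_i$ and satisfy $\bar A(u)\le D_i$ and $u\ge-\deg$ on $G$. We define degree functions on $G_i$ by
\[
\delta_i(f):=\sup\big(\{0\}\cup\{-u(f)\mid u\in\mathcal U_i\}\big),\qquad
\delta'_i(f):=\inf\max_l\delta_{i-1}(g_l).
\]
The infimum runs over all expressions $f=\sum b_lg_l$ with $b_l\in E_i$ and $g_l\in G_{i-1}$. We set $\delta_0':=\deg$. Note that $\delta_i'\le\deg$ on $G$, and that $\delta_{i-1}(Y_i)\le S_i$ by (3).

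\Step{1}{$G_i$ is stable under the Wronskians, and $\delta_i$ and $\delta_i'$ are $D_i$-bounded.}
Let $i\geq1$, and fix a basis $\omega_l\in G_{i-1}$ of $E_i$ over $E_{i-1}(Y_i)$. Then $E_i$ is spanned over $E_i^q$ by the elements $eY_i^a\omega_l$ with $e\in E_{i-1}$ and $0\le a<q$. On these elements, $\delta_{i-1}\le(q-1)S_i+O(1)$. By $E_i^q$-multilinearity and induction, $G_i$ is stable and $\delta'_i$ is $(D_{i-1}+2S_i)$-bounded. For $\delta_i$, apply Corollary \ref{c-W}.

\Step{2}{$\vol(\delta_i)\le\vol(\delta_i')$.}
As $G_i$ lies in a finitely generated algebra with the same fraction field, there is $0\neq g\in G_i$ such that $G_i[1/g]$ is finitely generated over $E_i$. We may assume that all primes not containing $g$ are good. By Proposition \ref{p-boundary}, each point of a minimal boundary of $-\delta_i'$ either is infinite on $g$ or belongs to $\mathcal U_i$.

Let $V$ have a basis $f_j$, and assume that $\delta_i<\rho$ on $V$. Fix $a\in\Z_{>0}$. Every point $w$ of the boundary satisfies $w(gf_j^a)\ge-\delta_i'(g)-a\rho$. Hence, for large $l$, we have $\delta_i'<l(\delta_i'(g)+a\rho+1)$ on the span of the $(gf_j^a)^l$. This span has self-intersection number $(al)^r(V^r)$. Letting $a\to\infty$, we get $(V^r)\le\vol(\delta_i')\rho^r$.

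\Step{3}{$\vol(\delta_i')\le2^{r+1}(S_i/m_i)\vol(\delta_{i-1})$ for $i\ge1$.}
Assume that $\delta_i'<\rho$ on $V'$. Then $V'\subset E_iV$ for a finite-dimensional $E_{i-1}$-subspace $V\subset G_{i-1}$ on which $\delta_{i-1}<\rho$. Let $U$ be the span of $1$ and $Y_i$. On the product $V^aU^b$, we have $\delta_{i-1}<a\rho+bS_i$. Restricting to the generic fibre of the map to $\P^1$ defined by $Y_i$, we see that $V^aU^b$ has self-intersection number at least $a^rb\,m_i(V'^r)$. Let $b/a\to\rho/S_i$.

\Step{4}{$\vol(\delta_0')\le d!\,C$.}
Assume that $\deg<\rho$ on $V$ and that $(V^d)>0$. Then $E$ is finite over the field generated by the ratios of elements of $V$. Choose a basis of this extension in $G$, and let $V_0$ be its $E_0$-span. The product of $V_0$ with $l$ copies of $V$ has dimension $(V^d)l^d/d!+o(l^d)$, and it has degree at most $l\rho+O(1)$. Now apply (2).

\medskip
Since $\vol(\delta_d)\ge1$, Steps 2--4 prove the proposition.
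\end{proof}

\section{Minimisers with bounded ramification}\label{s-min}

\subsection{Statement}

\begin{nota}\label{n-datum}
A {\em datum} of dimension $n$ and degree $D$ consists of the following.
\begin{enumerate}
\item A function field $F=k(x_1,\dots,x_n)(\theta)$ with $p$-basis $x$, such that $P(x,\theta)=0$ for an irreducible polynomial $P(x,Z)$ of degree at most $D$.
\item Elements $g_1,\dots,g_D\in F^\times$, each a quotient of polynomials in $(x,\theta)$ of degree at most $D$.
\item A continuous piecewise linear function $\psi:\R^D\to\R$. Each of its finitely many pieces is a linear form whose coefficients lie in $\frac1{D!}\Z$ and have absolute values summing to at most $D$.
\end{enumerate}
We set $\sigma:=dx$, $A:=A_\sigma$, $F_j:=k(x_1,\dots,x_j)$ and
\[
\Phi(v):=A(v)+\psi(v(g_1),\dots,v(g_D)).
\]
For $1\le j\le n$ and a divisorial valuation $u$ on $F_j$, let $\Phi_j(u)$ be the infimum of $\Phi$ over the divisorial extensions of $u$ to $F$. By Proposition \ref{p-approx}, it is also the infimum over all extensions.
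\end{nota}

Let $u'$ be a divisorial valuation on $F_{j+1}$ extending $u$. We call $u'$ {\em extremal} if it is a Gauss extension with respect to $x_{j+1}$, or if $\Phi_{j+1}(u'_\mu)>\Phi_{j+1}(u')$ for all rational $\mu<\lambda$ close to $\lambda$. Here we use the notation of Subsection \ref{ss-key}.

\begin{thm}\label{t-main}
There are integers $N_j>0$, depending only on $n$ and $D$, such that the following hold for $1\le j\le n$ and every divisorial valuation $u$ on $F_j$ with $\Phi_j(u)>-\infty$.
\begin{enumerate}
\item The infimum $\Phi_j(u)$ is attained at a divisorial valuation $v$. Both $v(F^\times)$ and $\Phi_j(u)$ lie in $\frac1{N_j}u(F_j^\times)$.
\item If $j<n$, then $u$ has an extremal extension $u'$ with $\Phi_{j+1}(u')=\Phi_j(u)$.
\end{enumerate}
\end{thm}

The proof is by descending induction on $j$. For $j=n$, the assertion holds because $[F:F_n]\le D$, and because $\Phi(v)\in\frac1{D!}v(F^\times)$ for divisorial $v$. In the rest of this section, we fix $j<n$ and assume the theorem for all larger indices.

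\subsection{Moving along the Berkovich line}

\begin{prop}\label{p-move}
Let $u'$ be a divisorial valuation on $F_{j+1}$ which extends a divisorial valuation $u$ on $F_j$, with $\Phi_{j+1}(u')>-\infty$. Let $\phi,m,\lambda$ be as in Subsection \ref{ss-key}, and let $\mu\in\Q$. Then
\[
\Phi_{j+1}(u'_\mu)-\Phi_{j+1}(u')\le
\begin{cases}
K_0\,m^{-1/(n+1)}(\lambda-\mu)&\text{if }\mu<\lambda,\\
K_1(m)\,(\mu-\lambda)&\text{if }\mu>\lambda,
\end{cases}
\]
where $K_0$ depends only on $n,D$, and $K_1(m)$ depends only on $n,D,m$.
\end{prop}

\begin{proof}
Set $L:=F_j$. Set $z:=\phi$ if $\mu<\lambda$, and $z:=1/\phi$ if $\mu>\lambda$. We write $K$ for positive constants depending only on $n$ and $D$, and also on $m$ in the second case.

By induction, we can choose successive extensions $u_{j+1}=u',u_{j+2},\dots,u_n,v$ to $F_{j+1},\dots,F_n,F$ such that $\Phi_i(u_i)=\Phi(v)$ for all $i>j$, and $u_i$ is extremal for $i\ge j+2$. For $i\ge j+2$, let $\phi_i$ be the key polynomial of $u_i$. We take $\phi_i=x_i$ if $u_i$ is a Gauss extension with respect to $x_i$.

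\Step{1}{An algebra with a degree function.}
Let $h$ be the product of $P_Z(x,\theta)$, the numerators and denominators of the $g_l$, and, in the second case, $\phi$. Set
\[
R:=L[x_{j+1},\dots,x_n,\theta,1/h].
\]
Let $R_e$ be the $L$-span of the products of at most $e$ of these generators, and let $\deg f$ be the least $e$ with $f\in R_e$. All primes of $R$ are good, $z\in R$, and $\deg(g_l^{\pm1})\le K$. The space $h^eR_e$ consists of polynomials of degree at most $Ke$ modulo $P$. Hence
\begin{equation}\label{e-Hilb}
\dim_LR_e\le K(e+1)^{n-j}.
\end{equation}

Expand the identity $P(x+\xi,\sum_\alpha\partial^\alpha(\theta)\xi^\alpha)=0$. It expresses $P_Z(x,\theta)\,\partial^\alpha\theta$ through products $\partial^{\beta_1}\theta\cdots\partial^{\beta_r}\theta$ with $0\ne\beta_i\neq\alpha$ and $\sum|\beta_i|\le|\alpha|$, with coefficients of degree at most $D$. By induction, $\deg\partial^\alpha\theta\le K(2|\alpha|-1)$ for $\alpha\ne0$. Inverting the Taylor series of $h$ gives $\deg\partial^\alpha(1/h)\le1+K|\alpha|$. As $\partial^\alpha L\subset L$, the Leibniz rule yields $\deg\partial^\alpha f\le\deg f+K|\alpha|$ on $R$. Thus $R$ is stable under $W_q$, and
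\begin{equation}\label{e-degW}
\deg W_q(f_1,\dots,f_Q)\le\sum\deg f_l+Kc_q.
\end{equation}

Let $E$ and $\bar\sigma$ be attached to $v$ as in Subsection \ref{ss-residual}. Set $E_i:=\Frac(\gr_vF_i)$ and $G:=E_j\cdot\gr_vR$. Give $G$ the degree function for which $\{\deg\le e\}$ is the $E_j$-span of $\ini(R_e)$. It satisfies (\ref{e-Hilb}), and it is $K$-bounded by (\ref{e-residual}) and (\ref{e-degW}).

Moreover, $G$ lies in a finitely generated $E_j$-subalgebra of $E$. Indeed, let $\pi$ and $\varpi$ be uniformisers of $u$ and $v$. There is an $\MO_u$-algebra $B\subset\MO_v$ of finite type such that $R\subset B[1/\pi]$, the centre of $v$ is $\varpi B$, and $\pi$ is a unit times a power of $\varpi$. Then $\gr_vR\subset(B/\varpi)[\ini(\varpi)^{\pm1}]$.

\Step{2}{The number $S:=\lim_l\deg(\ini z^l)/l$ satisfies $S\ge m^{1/(n+1)}/K$.}
We apply Proposition \ref{p-volume} to $E_j\subset\dots\subset E_n\subset E$, keeping these indices. Take $Y_{j+1}:=\ini z$ and $Y_i:=\ini\phi_i$ for $i\ge j+2$. Assumption (1) holds by (K3), with $m_{j+1}=m$. Assumption (2) holds with $D_j=K$. For (3), we may take any $S_{j+1}>S$, and we may take $S_i=1$ if $\phi_i=x_i$.

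For the remaining $i$, let $w$ be a valuation as in (3), with $w(Y_i)=-s<0$. Apply Proposition \ref{p-approx} to $w/s$ over the subfield $E_{i-1}(Y_i)$. We get a divisorial valuation $w'$ on $E$, trivial on $E_{i-1}$, such that
\[
w'(Y_i)=-1,\qquad\bar A(w')\le D_{i-1}/s+\epsilon,\qquad|w'(\ini g_l)|\le K/s+\epsilon.
\]
Apply Lemma \ref{l-perturb} to $F_{i-1}$, $w'$ and $\phi_i$, with $\eta=1/M$ for a large and sufficiently divisible integer $M$. By (K1), $v_\eta$ restricts on $F_i$ to $\tilde u:=(u_i)_{u_i(\phi_i)-\eta}$. Hence
\[
\Phi_i(\tilde u)-\Phi_i(u_i)\le\eta\big((D_{i-1}+DK)/s+(D+1)\epsilon\big).
\]
The left-hand side is positive, because $u_i$ is extremal. Both $\tilde u$ and $u_i$ have values in $\eta\Z$. So the left-hand side is at least $\eta/N_i$, by Theorem \ref{t-main}(1) for the index $i$. Letting $\epsilon\to0$, we see that (3) holds with $S_i:=N_i(D_{i-1}+DK)$.

These recursions give $S_i\le K(1+S_{j+1})$. Proposition \ref{p-volume} now yields $m\le KS(1+S)^n$, which proves Step 2.

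\Step{3}{A path of filtrations.}
For $\tau\ge0$ and $f\in R$, set
\[
\nu_\tau(f):=\sup_{f=\sum f_l}\ \min_l\big(v(f_l)-\tau\deg f_l\big).
\]
With $R_{-1}:=0$, it holds that
\begin{equation}\label{e-concave}
\nu_\tau(f)=\min_{e\ge0}\Big(\sup_{g\in R_{e-1}}v(f-g)-\tau e\Big).
\end{equation}
For ``$\le$'', take $g$ to be the sum of those $f_l$ which have degree $<e$. For ``$\ge$'', choose almost optimal $g_e\in R_{e-1}$, with $g_e=f$ for $e>\deg f$, and write $f=\sum(g_{e+1}-g_e)$.

Thus $\nu_\tau$ is a filtration with $v-\tau\deg\le\nu_\tau\le v$. In particular, it equals $u$ on $L$. By Corollary \ref{c-W} and (\ref{e-degW}), it is $(A(v)+K\tau)$-bounded. By (\ref{e-concave}), both $\nu_\tau(f)$ and $\bar\nu_\tau(f)$ are concave and Lipschitz in $\tau$ for $f\neq0$.

Taking $e=\deg(\ini f)$ in (\ref{e-concave}) gives $\nu_\tau(f)\le v(f)-\tau\deg(\ini f)$. Hence $\bar\nu_\tau(z)\le v(z)-\tau S$. We can therefore fix $\tau$ such that
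\begin{equation}\label{e-tau}
\bar\nu_\tau(z)=v(z)-|\mu-\lambda|,\qquad0<\tau\le|\mu-\lambda|/S.
\end{equation}

\Step{4}{$\cM(\nu_\tau)$ is connected.}
Suppose not. Then there are disjoint open sets of semivaluations $U'\ni v$ and $U''$ which cover $\cM(\nu_\tau)$, and $U''$ meets it. We have $\cM(\nu_\tau)=\bigcap_{\tau'>\tau}\cM(\nu_{\tau'})$. By compactness, $U'$ and $U''$ cover $\cM(\nu_{\tau'})$ for some $\tau'>\tau$.

By Shilov's idempotent theorem \cite[Theorem 7.4.1]{Ber90}, the completion of $(R,\nu_{\tau'})$ contains an idempotent which is $0$ on $U'$ and $1$ on $U''$. Approximating it, we find $f\in R$ which has positive value on $\cM(\nu_{\tau'})\cap U'$ and value $0$ on $\cM(\nu_{\tau'})\cap U''$. Then $\bar\nu_0(f)=v(f)>0$ and $\bar\nu_{\tau'}(f)=0$. Concavity gives $\bar\nu_\tau(f)>0$. This is impossible, since $f$ has value $0$ at a point of $\cM(\nu_\tau)$.

\Step{5}{Conclusion.}
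Restrict to $L[z]$. The image of $\cM(\nu_\tau)$ is a compact connected subset of the Berkovich line over the completion of $L$. It contains the Gauss point with value $v(z)$, and a point at which $z$ has value $\bar\nu_\tau(z)$. As the line is a tree, the image contains the Gauss point $\zeta$ with value $\bar\nu_\tau(z)$. Thus $\bar\nu_\tau\le\zeta$ on $L[z]$. The opposite inequality is clear.

Let $\cB$ be a minimal boundary of $\nu_\tau$. Take finitely many non-zero elements of $L[z]$. A point of $\cB$ at which their product is minimal agrees with $\zeta$ on each of them. By compactness, some $w\in\cB$ restricts to $\zeta$.

By Proposition \ref{p-boundary}, $w$ is a valuation with $A(w)\le A(v)+K\tau$. By (\ref{e-tau}) and (K1), it extends $u'_\mu$. The inequality $w\ge v-\tau\deg$, applied to $g_l^{\pm1}$, gives $|w(g_l)-v(g_l)|\le K\tau$. Therefore
\[
\Phi_{j+1}(u'_\mu)\le\Phi(w)\le\Phi(v)+K|\mu-\lambda|/S,
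\]
and Step 2 completes the proof.
\end{proof}

\subsection{The induction step}

\begin{proof}[Proof of Theorem \ref{t-main}]
Set $N:=N_{j+1}$. Choose $m_0\ge1$ with $K_0m_0^{-1/(n+1)}<1/N$. Choose $K\ge1$ larger than $K_0$ and than $K_1(m)$ for all $m\le m_0$.

Let $u'$ be a divisorial extension of $u$ to $F_{j+1}$. With the notation of Subsection \ref{ss-key}, write $\Gamma=\gamma\Z$ with $\gamma>0$, and $\lambda=\gamma a/b$ in lowest terms. We call $u'$ {\em small} if $m\le m_0$ and $b\le2NK$. In that case, $u(F_j^\times)$ has index at most $2NKm_0$ in the value group of $u'$.

If $b>1$, let $\lambda^-<\lambda<\lambda^+$ be $\gamma$ times the two Farey parents of $a/b$. Their denominators $b^\pm$ satisfy
\[
b^++b^-=b,\qquad|\lambda^\pm-\lambda|=\gamma/(bb^\pm).
\]
If $b=1$, set $\lambda^-:=\lambda-\gamma$ and $b^-:=1$. In both cases $\lambda^-\ge\lambda_0$, since $\lambda_0\in\Gamma\cup\{-\infty\}$. Define $s^\pm$ by
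\[
\Phi_{j+1}(u'_{\lambda^\pm})=\Phi_{j+1}(u')+s^\pm|\lambda^\pm-\lambda|.
\]
By (K2) and induction, $\Phi_{j+1}(u')\in\frac\gamma{Nb}\Z$ and $\Phi_{j+1}(u'_{\lambda^\pm})\in\frac\gamma{Nb^\pm}\Z$. Hence $s^\pm\in\frac1N\Z$. Assume that $u'$ is not small. There are two cases.
\begin{enumerate}
\item[(i)] $m>m_0$. Proposition \ref{p-move} gives $s^-<1/N$. Hence $s^-\le0$.
\item[(ii)] $m\le m_0$ and $b>2NK$. Proposition \ref{p-move} gives $s^++s^-\le2K<b/N$. On the other hand,
\[
\frac\gamma b(s^++s^-)=b^+\Phi_{j+1}(u'_{\lambda^+})+b^-\Phi_{j+1}(u'_{\lambda^-})-b\,\Phi_{j+1}(u')\in\frac\gamma N\Z.
\]
Hence $s^++s^-\le0$.
\end{enumerate}
So we can replace $u'$ by $u'_{\lambda^-}$ or $u'_{\lambda^+}$ without increasing $\Phi_{j+1}$. Such a replacement decreases $m$, or keeps $\phi$ and decreases $b$, or keeps $\phi$ and $b=1$ and moves $\lambda$ by $\gamma$ towards a finite $\lambda_0$. After finitely many replacements we reach a small valuation.

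On small valuations, $\Phi_{j+1}$ takes values in a fixed discrete group. Hence the infimum $\Phi_j(u)$ is attained at a small valuation, and (1) follows by induction.

Let us show (2). At a minimiser $u'$ which is not small, we have $s^\pm\ge0$, and so $s^-=0$ in both cases. Order valuations by their values on $F_j[x_{j+1}]$. Using only the replacements by $u'_{\lambda^-}$, we see that every minimiser is greater than or equal to a small one. In particular, below a small minimiser which is not extremal there is a strictly smaller small minimiser.

By (K2), the valuations below a given one form finitely many segments. Those which are not Gauss extensions with respect to $x_{j+1}$ lie in a bounded part of these segments, which contains only finitely many small valuations. So the process ends at an extremal minimiser.
\end{proof}

\section{Bertini theorems}\label{s-Bertini}

\subsection{Thresholds on projective pairs}\label{ss-lct}

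Let $(X,\Delta)$ be a projective pair of dimension $d$. Write $K(X)=k(y_1,\dots,y_d)(\theta)$ with $y$ a $p$-basis and $\theta\neq0$. If $\MO_X(B)\subset K(X)$ is an invertible sheaf generated by sections $f_i$, then $w(B)=-\min w(f_i)$. Every Cartier divisor is a difference of such divisors. Applying this to a multiple of ${\rm div}(dy)+\Delta$, we get
\begin{equation}\label{e-pair}
A_{X,\Delta}(w)=A_{dy}(w)+\psi_0(w(g_1),w(g_2),\dots)
\end{equation}
for finitely many $g_l\in K(X)^\times$ and a rational piecewise linear homogeneous function $\psi_0$.

Set $F:=K(X)(t)$ and $x:=(t,y)$. For a valuation $v$ on $F$, set
\[
\Psi(v):=A_{dx}(v)-v(t)+\psi_0(v(g_1),v(g_2),\dots).
\]
By (\ref{e-Gauss}), $\Psi(v)\ge A_{X,\Delta}(v|_{K(X)})$ for divisorial $v$, with equality for Gauss extensions.

Let $\|v\|$ be the maximum of the absolute values of $v$ on the $y_i$, the $g_l$, $\theta$ and $P_Z(y,\theta)$, where $P$ is the equation of $\theta$. As $A_{dx}(v)\ge v(t)+\sum v(y_i)$, there is an integer $C>0$ with $\Psi(v)\ge-C\|v\|$. We set
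\begin{equation}\label{e-Theta}
\Theta(v):=\Psi(v)+(C+1)\max(0,\|v\|-v(t)).
\end{equation}
If $v(t)=1$, then $\Theta(v)\ge-C$. If moreover $\Theta(v)<0$, then $\|v\|\le C+1$.

\begin{prop}\label{p-lct}
Let $(X,\Delta)$ be a projective lc pair and let $H\ne0$ be an effective Cartier divisor. Then $c:=\lct(X,\Delta;H)$ equals $A_{X,\Delta}(w)/w(H)$ for some divisorial $w$.
\end{prop}

\begin{proof}
Take an integer $\Lambda>c$ and set $\Phi(v):=\Psi(v)+\Lambda\max(0,v(t)-v(H))$. This comes from a datum, and $\Phi_1(\ord_t)=c$. Let $v$ be a minimiser given by Theorem \ref{t-main}, and let $w:=v|_{K(X)}$. Then
\[
c\ge A_{X,\Delta}(w)+\Lambda\max(0,1-w(H)),\qquad A_{X,\Delta}(w)\ge c\,w(H).
\]
This forces $w(H)\ge1$ and $A_{X,\Delta}(w)\le c$.
\end{proof}

\begin{rem}
The proof also bounds the denominator of $c$ in terms of the dimension and degree of the datum. For instance, the thresholds of all hypersurfaces of degree at most $D$ in $\P^d$, in all positive characteristics, form a finite set.
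\end{rem}

\begin{lem}\label{l-bc}
Let $(X,\Delta)$ be lc and let $k'\supset k$ be algebraically closed. Then $(X_{k'},\Delta_{k'})$ is lc, and each of its divisorial valuations of log discrepancy zero is the base change of one on $X$.
\end{lem}

\begin{proof}
Let $w$ be a divisorial valuation centred on $X_{k'}$. If it is trivial on $K(X)$, then its centre is a smooth point outside $\Delta_{k'}$, and its log discrepancy is positive. Otherwise $w|_{K(X)}=a\ord_E$, for a smooth divisor $E$ on a smooth birational model $Y$. The centre of $w$ on $Y_{k'}$ lies over the generic point of $E$, so
\[
A_{X_{k'},\Delta_{k'}}(w)=A_{Y_{k'},E_{k'}}(w)+aA_{X,\Delta}(\ord_E).
\]
The first term on the right is non-negative, and it vanishes only if $w=a\ord_{E_{k'}}$.
\end{proof}

\subsection{Families}

\begin{thm}\label{t-family}
Let $(\mathcal X,\Delta)$ be a pair, and let $\mathcal X\to T$ be a projective morphism to a variety whose geometric generic fibre $X_{\bar\eta}$ is normal and integral. Let $H$ be an effective Cartier divisor on $\mathcal X$. Then the following hold for a general closed point $b\in T$.
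\begin{enumerate}
\item $(X_b,\Delta_b)$ is lc (resp.\ klt) if and only if $(X_{\bar\eta},\Delta_{\bar\eta})$ is.
\item If these pairs are lc, then $\lct(X_b,\Delta_b;H_b)=\lct(X_{\bar\eta},\Delta_{\bar\eta};H_{\bar\eta})$.
\end{enumerate}
\end{thm}

\begin{proof}
A divisor over $X_{\bar\eta}$ spreads out to general fibres, with the same log discrepancy and the same order along $H$. So the main point is to show that general fibres are lc if $(X_{\bar\eta},\Delta_{\bar\eta})$ is. Granting this, (2) follows from Proposition \ref{p-lct}, by considering $\Delta+cH$ for the generic threshold $c$. For the klt case, apply (2) to an $H$ containing the support of $\Delta$ and the singular loci of general fibres. Its generic threshold is positive by Proposition \ref{p-lct}.

Suppose that $(X_{\bar\eta},\Delta_{\bar\eta})$ is lc, but that the fibres over a dense set $T'$ of closed points are not. Choose the presentation (\ref{e-pair}) on the generic fibre. After shrinking $T$, it specialises to each geometric fibre. Hence the functions $\Theta_b$ of (\ref{e-Theta}) come from data of a fixed degree.

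Let $b\in T'$. Rescale a valuation of negative log discrepancy and take its Gauss extension. This shows that the infimum of $\Theta_b$ over $\ord_t$ is negative. By Theorem \ref{t-main}, there is a valuation $v_b$ with
\[
v_b(t)=1,\qquad\Psi_b(v_b)\le-1/N_1,\qquad\|v_b\|\le C+1,
\]
where $N_1$ and $C$ are independent of $b$. In particular, the numbers $A_{dx}(v_b)$ are bounded.

Take an ultrafilter on $T'$ containing all its non-empty Zariski open subsets. The corresponding ultrapower $k^*$ of $k$ is algebraically closed and contains $K(T)$. An element $f$ of $k^*[t,y,\theta,1/P_Z]$ is represented by a family $(f_b)$ of bounded degree. The formula $v(f):=\lim v_b(f_b)$ defines a semivaluation on this ring, all of whose primes are good.

The inequalities $v_b(J(f_b))\ge\sum v_b(f_{i,b})-A_{dx}(v_b)$ pass to the limit. By Lemma \ref{l-kernel}, $v$ is a valuation with $A_{dx}(v)\le\lim A_{dx}(v_b)$. Hence $\Psi(v)\le-1/N_1$. By Proposition \ref{p-approx}, there is a divisorial valuation over $k^*$ with $\Psi<0$. So the fibre over $k^*$ is not lc, which contradicts Lemma \ref{l-bc}.
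\end{proof}

\subsection{Compactifications}

Recall that boundaries may have negative coefficients.

\begin{prop}\label{p-compact}
Every affine lc pair $(X,\Delta)$ is the restriction of a projective lc pair to an open subset.
\end{prop}

\begin{proof}
Take a finite separable morphism $y:X\to\mathbb A^d$. Choose a projective pair $(\bar X,\bar\Delta)$ extending $(X,\Delta)$, such that $y$ extends to a morphism $\bar X\to\P^d$. Let $\partial$ be the pullback of the hyperplane at infinity. Then $\bar X\setminus X$ is the support of $\partial$, and $w(\partial)=\max(0,-w(y_1),\dots,-w(y_d))$. It suffices to show that $(\bar X,\bar\Delta-\Lambda\partial)$ is lc for $\Lambda\gg0$.

Let $a=(a_{il})$ be a $d\times d$ matrix of indeterminates, and set $z_i:=\sum_la_{il}y_l$. We work on $F:=K(X)(t,a)$ with the $p$-basis $x:=(t,a,z_1,\dots,z_d)$. Define $\Theta$ for $(\bar X,\bar\Delta)$ by the same formulae as in Subsection \ref{ss-lct}.

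Let $\mathcal V_i$ be the set of divisorial valuations which are monomial in $(t,a,z_1,\dots,z_i)$, with value $1$ on $t$ and $0$ on the other entries. On $\mathcal V_0$, the element $\det a=\pm dx/(dt\wedge da\wedge dy)$ has value $0$. Hence we still have $\Theta\ge-C$ and $\Theta(v)\ge A_{\bar X,\bar\Delta}(v|_{K(X)})$ on $\mathcal V_0$. Equality holds in the latter for Gauss extensions with $\|v\|\le1$. By homogeneity, it is enough to find integers $\Lambda_i\geq0$ such that
\[
\Theta(v)+\Lambda_i\,v(\partial)\ge0\qquad\text{for all }v\in\mathcal V_i.
\]

We use descending induction on $i$. If $v\in\mathcal V_d$, then $v(y_l)\ge0$ for all $l$. So $v$ is centred on $X$, and $\Lambda_d=0$ works.

Let $v\in\mathcal V_{i-1}$. Let $F'$ be generated over $K(X)$ by the first $i-1$ rows of $a$. Replace $v$ by the Gauss extension of $v|_{F'}$, with value $1$ on $t$ and $0$ on the other rows. The new valuation lies in $\mathcal V_{i-1}$, it is unchanged on $K(X)$, and $\Theta$ does not increase by (\ref{e-Gauss}). If $\beta:=v(\partial)$ is zero, then $\Theta(v)\ge0$.

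Assume that $\beta>0$. Then $v(z_i)=-\beta$. Grade the initial forms by the values of $v|_{F'}$, giving weight $0$ to the Gauss variables. In this grading $z_i$ has weight $-\beta\ne0$, while $t,a,z_1,\dots,z_{i-1}$ have weight $0$. Hence $v$ is a Gauss extension with respect to $z_i$ over $k(t,a,z_1,\dots,z_{i-1})$.

Apply Proposition \ref{p-move} to the function $\Theta(v)+\Lambda_iv(\partial)$, with $m=1$, $\lambda=-\beta$ and $\mu=0$. Its infimum on $\mathcal V_i$ is non-negative, so
\[
0\le\Theta(v)+\Lambda_i\beta+K_1(1)\beta.
\]
Thus any integer $\Lambda_{i-1}\ge\Lambda_i+K_1(1)$ works.
\end{proof}

\subsection{General members and semi-ample perturbations}

\begin{thm}\label{t-Bertini}
Let $(X,\Delta)$ be an lc pair and let $\varphi:X\to\P^N$ be a morphism. Then there exists $c\in\Q_{>0}$ such that $(X,\Delta+c\,\varphi^*H)$ is lc for a general hyperplane $H$.
\end{thm}

\begin{proof}
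Taking a finite open cover, we may assume that $X$ is affine. Compactify by Proposition \ref{p-compact}, and take the crepant pullback to the normalised graph of $\varphi$. Thus we may assume that $X$ is projective. We may also assume that $\varphi$ is non-constant.

Let $k'$ be an algebraic closure of the function field of the dual projective space, and let $H'$ be the generic member over $k'$. By Lemma \ref{l-bc}, $(X_{k'},\Delta_{k'})$ is lc. Let $c$ be its threshold with respect to $H'$. By Proposition \ref{p-lct}, $c$ is rational and is computed by a divisorial valuation $w$ with $w(H')>0$.

Suppose that $c=0$. By Lemma \ref{l-bc}, the centre of $w$ is the base change of a non-empty subvariety of $X$. But $H'$ contains no such subvariety, a contradiction. Hence $c>0$. Now apply Theorem \ref{t-family} to the universal member in $X\times(\P^N)^*$.
\end{proof}

\begin{thm}\label{t-perturb}
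Fix $\mathbb K\in\{\Q,\R\}$ and $0<\epsilon<1$. Let $(X,\Delta)$ be an lc pair over a perfect field $k$ of characteristic $p>0$, and let $B$ be a semi-ample $\mathbb K$-Cartier $\mathbb K$-divisor. Then there exists an effective $B'\sim_{\mathbb K}B$ such that
\[
w(B')\le\epsilon\,A_{X,\Delta}(w)
\]
for all divisorial $w$ centred on $X$. In particular, $(X,\Delta+B')$ is lc and has the same lc places as $(X,\Delta)$, and it is klt if $(X,\Delta)$ is.
\end{thm}

\begin{proof}
The divisor $B$ is a non-negative combination of base point free Cartier divisors. Decreasing $\epsilon$, we may assume that $\MO_X(B)=\varphi^*\MO(1)$ for a morphism $\varphi:X\to\P^N$. Set $d:=\dim X$. Let $c$ be given by Theorem \ref{t-Bertini} for all components of $X_{\bar k}$.

Take $r\geq d/(c\epsilon)$ general members $H_1,\dots,H_r$ over $\bar k$, such that no $d+1$ of them have a common point. For each $w$, at most $d$ of the numbers $w(H_i)$ are non-zero, and each is at most $A_{X_{\bar k},\Delta_{\bar k}}(w)/c$. So $\frac1r\sum H_i$ satisfies the required inequality over $\bar k$, and so does each of its Galois conjugates.

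The average of these conjugates descends to a divisor $B'\sim_\Q B$ on $X$. Log discrepancies do not change under separable algebraic extensions of $k$, so $B'$ is as required.
\end{proof}

\subsection{An example}

The following elementary example shows that one cannot take $c=1$ in Theorem \ref{t-Bertini}, even for closed immersions.

\begin{ex}\label{e-sharp}
Let $X:=\P^1_{s_0,s_1}\times\P^2_{x,y,z}$ and $\Delta:=\frac2p\{s_0x^p+s_1y^p=0\}$. The blowup of the curve $Z:=\{x=y=0\}$ is a log resolution, and its exceptional divisor has log discrepancy $0$. Hence $(X,\Delta)$ is lc.

Every effective ample Cartier divisor $H$ contains a point of $Z$. In suitable coordinates $(\tau,\xi,\upsilon)$ at this point, the support of $\Delta$ is $\{\xi^p+\tau\upsilon^p=0\}$. The monomial valuation $w$ with weights $(p,p+1,p)$ satisfies
\[
A_{X,\Delta}(w)=(3p+1)-2(p+1)=p-1,\qquad w(H)\ge p.
\]
Therefore $\lct(X,\Delta;H)\le1-1/p$.
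\end{ex}

\begin{thebibliography}{Mac36}

\bibitem[Ax70]{Ax70} J.~Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[Ber90]{Ber90} V.~G.~Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr., vol.~33, Amer. Math. Soc., 1990.

\bibitem[Can17]{Can17} E.~Canton, \emph{Berkovich log discrepancies in positive characteristic}, arXiv:1711.03002.

\bibitem[CL12]{CL12} P.~Cascini and V.~Lazi\'c, \emph{New outlook on the minimal model program, I}, Duke Math. J. \textbf{161} (2012), 2415--2467.

\bibitem[Chr79]{Chr79} G.~Christol, \emph{Ensembles presque p\'eriodiques $k$-reconnaissables}, Theoret. Comput. Sci. \textbf{9} (1979), 141--145.

\bibitem[CP19]{CP19} V.~Cossart and O.~Piltant, \emph{Resolution of singularities of arithmetical threefolds}, J. Algebra \textbf{529} (2019), 268--535.

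\bibitem[Das17]{Das17} O.~Das, \emph{Finiteness of log minimal models and nef curves on $3$-folds in characteristic $p>5$}, arXiv:1711.10901.

\bibitem[FJ05]{FJ05} C.~Favre and M.~Jonsson, \emph{Valuations and multiplier ideals}, J. Amer. Math. Soc. \textbf{18} (2005), 655--684.

\bibitem[KK10]{KK10} K.~Kaveh and A.~G.~Khovanskii, \emph{Mixed volume and an extension of intersection theory of divisors}, Mosc. Math. J. \textbf{10} (2010), 343--375.

\bibitem[KK05]{KK05} H.~Knaf and F.-V.~Kuhlmann, \emph{Abhyankar places admit local uniformization in any characteristic}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 833--846.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math., vol.~134, Cambridge Univ. Press, 1998.

\bibitem[Lee26]{Lee26} D.-W.~Lee, \emph{Semiample perturbations over arbitrary fields}, arXiv:2610.07908.

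\bibitem[Mac36]{Mac36} S.~MacLane, \emph{A construction for absolute values in polynomial rings}, Trans. Amer. Math. Soc. \textbf{40} (1936), 363--395.

\bibitem[PS26]{PS26} T.~Polstra and A.~Simpson, \emph{Bertini's theorem for $F$-rationality is false}, arXiv:2609.18921.

\bibitem[R\"ut14]{Rut14} J.~R\"uth, \emph{Models of curves and valuations}, Ph.D. thesis, Universit\"at Ulm, 2014.

\bibitem[ST20]{ST20} K.~Sato and S.~Takagi, \emph{General hyperplane sections of threefolds in positive characteristic}, J. Inst. Math. Jussieu \textbf{19} (2020), 647--661.

\bibitem[SZ13]{SZ13} K.~Schwede and W.~Zhang, \emph{Bertini theorems for $F$-singularities}, Proc. Lond. Math. Soc. (3) \textbf{107} (2013), 851--874.

\bibitem[Tan17]{Tan17} H.~Tanaka, \emph{Semiample perturbations for log canonical varieties over an $F$-finite field containing an infinite perfect field}, Internat. J. Math. \textbf{28} (2017), 1750030.

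\bibitem[Tan22]{Tan22} H.~Tanaka, \emph{Bertini theorems admitting base changes}, arXiv preprint, 2022.

\bibitem[Tem16]{Tem16} M.~Temkin, \emph{Metrization of differential pluriforms on Berkovich analytic spaces}, in: Nonarchimedean and tropical geometry, Simons Symposia, Springer, 2016, 195--285.

\bibitem[XZ21]{XZ21} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021), 149--176.

\end{thebibliography}

\end{document}
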